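# Torsion of every prime order in the Goussarov–Habiro filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, we prove that infinitely many graded quotients of the $Y$-filtration on homology cylinders contain elements of order $p$. The same holds for the grope filtration on knots in $S^3$. The proof applies Kuperberg's method for Jacobi diagrams with polynomial coefficients to diagrams with beads. The method also shows that the hair map is not injective at five loops, and that the rational lift of the Kontsevich integral distinguishes a knot from its reverse.

## 1. Introduction

Let $\mathcal{IC}_g$ be the monoid of homology cylinders over a surface $\Sigma$ of genus $g$ with one boundary component. The $Y_n$-equivalence relation of Goussarov and Habiro is generated by surgeries on connected claspers with $n$ trivalent vertices, or *nodes*. It defines a filtration whose graded quotients $Y_n\mathcal{IC}_g/Y_{n+1}$ are finitely generated abelian groups [Ha, HM].

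The counterpart for knots in $S^3$ is the grope filtration $G_k$ of Conant and Teichner. Grope cobordism of class $n+1$ is generated by simple clasper surgeries with $n$ nodes [CT].

Over $\mathbb Q$, both graded groups are spaces of Jacobi diagrams [CHM, CT]. Their torsion is poorly understood.

* For homology cylinders, 2-torsion was found in [MM, CST, NSS1] and is studied further in [Sp].
* Nozaki, Sato and Suzuki found 3-torsion in $Y_6\mathcal{IC}_g/Y_7$ [NSS2].
* For the grope filtration, 2-torsion was found in low degrees [CT].

To my knowledge, no element of prime order $p\ge5$ was known in either filtration, and no odd torsion was known in the grope filtration. We show that every prime occurs.

**Theorem A.** *Let $p$ be a prime. Let $E_n$ denote either $Y_n\mathcal{IC}_g/Y_{n+1}$, for a fixed $g\ge1$, or $G_{n+1}/G_{n+2}$. Then $E_n$ contains an element of order $p$ for infinitely many $n$. More precisely, if $p^{e_n}$ is the exponent of the $p$-primary torsion of $E_n$, then*
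$$e_1+\dots+e_n\ \ge\ \frac{n}{3p}-c_p$$
*for a constant $c_p$.*

The torsion comes from the kernel of the *hair map*, which expands beads into legs. This map was conjectured to be injective, both for Laurent polynomial beads and for rational beads [Oh, Conjecture 3.22]. It is injective at two loops [Mar]. Patureau-Mirand [PM] gave a counterexample with seventeen loops, using a zero divisor in Vogel's algebra. We improve this to five loops for Laurent beads, and to the optimal three loops for rational beads.

**Theorem B.** *The hair map is not injective on connected five-loop diagrams with beads in $\mathbb Q[t^{\pm1}]$.*

**Theorem C.** *There is a knot $K\subset S^3$, S-equivalent to its reverse $-K$, such that the Garoufalidis–Kricker invariants $Z^{\rm rat}(K)$ and $Z^{\rm rat}(-K)$ differ at three loops. In particular, the hair map is not injective on three-loop diagrams with rational beads.*

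By contrast, the Kontsevich integral itself cannot distinguish any knot from its reverse through three loops [MO], or through four [Ku].

**Method.** Kuperberg [Ku] treats a weight system as a family of polynomial functions on the cohomology of trivalent graphs. His vanishing arguments have two steps.

1. Sliding an edge around a cycle shows that the weight is invariant under a transvection, modulo simpler graphs.
2. A polynomial that is periodic in some direction is constant in that direction.

Step 1 holds for any coefficients, while step 2 is special to polynomials in characteristic zero. We use the two steps to construct a beaded diagram that every polynomial weight system kills, but that a weight supported on $pH^1(\Gamma;\mathbb Z)$ detects. That weight comes from the $p$-fold branched cover, and we prove that it is $p$-adically continuous for the filtration. This forces torsion.

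Detecting the kernel of the hair map by divisibility in $H^1$ is an idea from [PM]. The relation between beads and branched covers is from [GK2].

**Scope.** We do not identify the degrees in which the torsion occurs. We also do not decide the torsion conjectures in [Oh] for the Vassiliev filtration or for homology spheres.

## 2. Conventions and quoted results

### Diagrams

Jacobi diagrams are taken over $\mathbb Q$, modulo AS and IHX. A connected diagram with $h$ loops and $\ell$ legs has $2h-2+\ell$ nodes.

A *beaded diagram* is a vertex-oriented trivalent graph whose oriented edges are labelled by rational functions of $t$. The relations are the following.

* AS, and IHX when the central edge is labelled 1.
* Linearity in each label.
* Reversing an edge replaces its label $f(t)$ by $f(t^{-1})$.
* Holonomy: the labels of three edges pointing out of a vertex may all be multiplied by $t$.

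Thus a diagram with monomial labels is a pair $(\Gamma,v)$ with $v\in H^1(\Gamma;\mathbb Z)$. For labels regular at $1$, the map $\operatorname{Hair}$ substitutes $t=e^x$ and replaces $x^k$ on an edge by $k$ legs.

### Invariants

A *pair* $(M,K)$ is an oriented knot in an oriented integral homology sphere. We write $O$ for the unknot in $S^3$.

Let $Z(M,K)$ be the Kontsevich–LMO invariant of the zero-framed long knot, with $Z(S^3,O)=1$. We discard diagrams that have a legless component. With $\chi$ the PBW isomorphism, put
$$z=\chi^{-1}\log Z .$$
This is a series of connected diagrams with legs, and it is additive under connected sum. It is also defined, and additive, for null-homologous knots in rational homology spheres.

### Claspers

A *Y-link* is a disjoint union of one-node claspers in $M\setminus K$. Any clasper becomes a Y-link when each edge between two nodes is cut by inserting a small Hopf pair of leaves.

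A zero-framed leaf is *free* if it bounds a disc whose interior misses the knot and the Y-link. A component with a free leaf can be deleted without changing the result of surgery [Ha, GGP]. Deleting it frees the Hopf partners of its leaves. Hence:

**(F)** If the components of a Y-link are connected to one another through small Hopf pairs, then surgery on any proper sublink leaves $(M,K)$ unchanged.

For a connected diagram $D$ with at least one leg, let $K_D\subset S^3$ be the knot obtained from $O$ by surgery on a simple clasper of shape $D$. Its leaves are meridians of $O$.

For a function $F$ on the subsets of a finite set, put
$$F[R]=\sum_{S\subset R}(-1)^{|R\setminus S|}F(S),\qquad\text{so that}\qquad F(S)=\sum_{R\subset S}F[R].$$
If $I_0,\dots,I_r$ are disjoint, then
$$\sum_{T\subset\{1,\dots,r\}}(-1)^{r-|T|}\,F\Big(I_0\cup\bigcup_{j\in T}I_j\Big)=\sum_R F[R],\tag{1}$$
where $R$ runs over the subsets of $I_0\cup\dots\cup I_r$ that meet each of $I_1,\dots,I_r$. We use this notation when $F(S)$ is an invariant of the result of surgery on a sublink $S$.

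A Y-link $G$ is *null* if every leaf has linking number zero with $K$. Its *contraction* $\langle G\rangle$ is defined as follows. Take one tripod for each component, and sum over all ways of joining the leaves in pairs. Label each resulting edge by the equivariant linking number of its two leaves. Signs are fixed so that (Q1) holds, and do not depend on the orientation of $K$.

### Quoted results

**(Q1)** [GK1; Mo, Theorem 1.1]. If $G$ is null with $r$ components, then $Z^{\rm rat}[G]=\langle G\rangle$ plus terms with more than $r$ vertices. Null surgery preserves the S-equivalence class [GR].

**(Q2)** [GR, GK1]. Let $G$ be a null Y-link for $(S^3,O)$ with $r$ components. The $h$-loop part of $z[G]$ vanishes if $r>2h-2$. If $r=2h-2$, it is the hair image of the connected part of $\langle G\rangle$, with legless terms discarded.

**(Q3)** [CHM, Mas]. For any Y-link $G$ with $n$ components, $\chi^{-1}Z[G]$ has no terms with fewer than $n$ nodes. Up to sign, its $n$-node part is the sum over all ways of joining some leaves in pairs and turning the others into legs. A pair is weighted by its linking number, and a leg by the linking number of its leaf with $K$.

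Together with (F), this has two consequences.

* A $Y_n$-surgery changes $z$ by an *integer* combination of connected $n$-node diagrams, plus terms with more nodes.
* If $D$ has $n$ nodes, then $z(K_D)=\pm D$ plus terms with more nodes.

**(Q4)** A $Y_2$-surgery inside a handlebody can be realized by $\pm1$-surgery on a boundary link in that handlebody. Indeed, it is realized by regluing along a surface by an element of the commutator subgroup of the Torelli group [Ha, HM]. Such an element is a product of twists on separating curves [Jo], which we place on parallel copies of the surface.

**(Q5)** [CT, Theorem 1.1]. Knots modulo grope cobordism of class $n+1$ form an abelian group. The terms of $z$ with fewer than $n$ nodes define a homomorphism on this group whose kernel is the torsion subgroup.

**(Q6)** [Ha, CHM, HM]. The quotient $\mathcal{IC}_g/Y_n$ is a group. The $n$-node part of the LMO functor defines a homomorphism on $Y_n\mathcal{IC}_g/Y_{n+1}$ whose kernel is the torsion subgroup.

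The groups $\mathcal{IC}_g/Y_1$ and knots modulo class 2 are trivial.

## 3. Five-loop diagrams killed by the hair map

We write beaded diagrams in the notation of a metric Lie algebra. A vertex is the bracket, an edge is the metric, and the bead $t$ is an isometric automorphism. The identities used below are antisymmetry, the Jacobi identity and $t\operatorname{ad}_y=\operatorname{ad}_{ty}t$. These are the AS, IHX and holonomy relations, so the computation is valid for diagrams.

Define a one-ended diagram $\tau_n$, the *tadpole*, and a two-ended diagram $d_n$, the *digon*, by
$$\langle\tau_n,y\rangle=\operatorname{tr}(\operatorname{ad}_y t^n),\qquad \langle d_ny,y'\rangle=\operatorname{tr}(\operatorname{ad}_y\operatorname{ad}_{y'}t^n).$$
By holonomy, $t\tau_n=\tau_n$ and $td_n=d_nt$.

The next lemma is a beaded form of Kuperberg's leg-by-digon argument.

**Lemma 1.** $(1-t^{-n})\,[d_n,d_m]=0$ *for all integers $m$ and $n$.*

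*Proof.* Slide the end $y$ once around the digon:
$$\begin{aligned}\operatorname{tr}(\operatorname{ad}_y\operatorname{ad}_{y'}t^n)&=\operatorname{tr}(\operatorname{ad}_{y'}\operatorname{ad}_{t^ny}t^n)\\&=\operatorname{tr}(\operatorname{ad}_{t^ny}\operatorname{ad}_{y'}t^n)-\langle\tau_n,[t^ny,y']\rangle .\end{aligned}$$
This says $d_n=d_nt^n-\operatorname{ad}(\tau_n)t^n$, that is,
$$(1-t^{-n})d_n=\operatorname{ad}(\tau_n).$$
Since $t\tau_n=\tau_n$, the operator $\operatorname{ad}(\tau_n)$ commutes with $t$. Therefore
$$\langle d_m[\tau_n,y],y'\rangle+\langle d_my,[\tau_n,y']\rangle=\operatorname{tr}\big[\operatorname{ad}(\tau_n),\ \operatorname{ad}_y\operatorname{ad}_{y'}t^m\big]=0 .$$
So $\operatorname{ad}(\tau_n)$ commutes with $d_m$, and the lemma follows. ∎

Fix a prime $p$, and put
$$Q=\operatorname{tr}\big([d_1,d_2]^2\big),\qquad X=\operatorname{tr}\big((t-1)\,[d_p,d_{2p}]^2\big).$$
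Each is a signed sum of four necklaces of four digons. Such a necklace is connected, with eight vertices and five loops.

Define a linear map $L$ on connected diagrams with Laurent beads by
$$L(\Gamma,v)=\begin{cases}(\Gamma,v/p)&\text{if }v\in pH^1(\Gamma;\mathbb Z),\\0&\text{otherwise.}\end{cases}$$
It is well defined, because AS, IHX and graph isomorphisms identify the integral cohomology groups involved.

**Proposition 2.**

(a) $\operatorname{Hair}(X)=0$.

(b) $L(X)=-Q$.

(c) *For some $m\ge1$, the $m$-leg part of $\operatorname{Hair}(Q)$ is nonzero.*

*Proof.* (a) The polynomial $1-t^{-p}$ has a simple zero at $t=1$. So for each $N$ there is $f\in\mathbb Q[t^{\pm1}]$ with
$$t-1\equiv f\cdot(1-t^{-p})\pmod{(t-1)^N}.$$
By Lemma 1, we may replace the label $t-1$ in $X$ by a multiple of $(t-1)^N$. Hence $\operatorname{Hair}(X)$ has no terms with fewer than $N$ legs, for every $N$.

(b) In $\operatorname{tr}(t\,[d_p,d_{2p}]^2)$, the class $v$ is $1$ modulo $p$ on a cycle going around the necklace. So $L$ kills this term. It takes the remaining term to $-Q$.

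(c) Evaluate $Q$ in $\mathfrak{sl}_3$, with $t=e^{\operatorname{ad}x}$ and $x$ in the real Cartan plane $\mathfrak h$. The result is an analytic function of $x$ whose Taylor series is the evaluation of $\operatorname{Hair}(Q)$. It vanishes at $x=0$, so it suffices to show that it is not identically zero.

The operators $d_n$ commute with $\operatorname{ad}\mathfrak h$. They are therefore scalars on each root space, and $[d_1,d_2]$ vanishes there. On $\mathfrak h$,
$$d_n=\sum_{\alpha>0}2\cosh(n\alpha(x))\;\alpha\otimes\alpha .$$
The three operators $\alpha\otimes\alpha$ form a basis of the symmetric operators on $\mathfrak h$, and their sum is a scalar.

Choose $x$ so that the positive roots take the values $1,2,3$. Since $\cosh2u=2\cosh^2u-1$, a Vandermonde determinant shows that $1,d_1,d_2$ are linearly independent on $\mathfrak h$. Commuting symmetric operators on a plane span at most two dimensions. So $[d_1,d_2]$ is a nonzero skew operator on $\mathfrak h$, and its square has negative trace. ∎

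Parts (b) and (c) show that $X\ne0$. With part (a), this proves **Theorem B**.

## 4. A $p$-adically continuous invariant

Choose $m$ as in Proposition 2(c). Choose a linear functional $w$, supported on connected diagrams with five loops and $m$ legs, such that $w(\operatorname{Hair}Q)\ne0$.

For a pair $(M,K)$, let $\widetilde M$ be the $p$-fold cyclic branched cover and $\widetilde K$ the preimage of $K$. The manifold $\widetilde M$ is a rational homology sphere, as the next proof also shows. Define
$$\lambda(M,K)=w\big(z(\widetilde M,\widetilde K)\big)\in\mathbb Q .$$
This invariant is additive under connected sum. Let $v_p$ denote the $p$-adic valuation.

Call a link in $M\setminus K$ *admissible* if it is $\pm1$-framed and its components have linking number zero with one another and with $K$.

**Lemma 3.** *There is a constant $c$ such that $v_p(\lambda[R])\ge |R|/p-c$ for every admissible link $R$ in $(S^3,O)$.*

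*Proof.* Fix an admissible link $C$. Call a function $F$ on its sublinks *$c$-small* if $v_p(F[R])\ge|R|/p-c$ for all $R\subset C$.

Any sum of $c$-small functions is $c$-small. Moreover
$$(FF')[R]=\sum_{R_1\cup R_2=R}F[R_1]\,F'[R_2],$$
so the product of a $c$-small and a $c'$-small function is $(c+c')$-small. We must show that $\lambda$ is $c$-small with $c$ independent of $C$.

The branched cover of $(S^3,O)$ is again an unknot $\widetilde O$ in $S^3$. For $S\subset C$, the branched cover of the surgered pair is obtained by surgery on the preimage $\widetilde S$. Every component of $\widetilde S$ has linking number zero with $\widetilde O$.

*The inverse linking matrix.* View the linking matrix $B$ of $\widetilde C$ as a matrix over $\mathbb Z[\sigma]/(\sigma^p-1)$, where $\sigma$ is the deck transformation. Setting $\sigma=1$ gives the linking matrix $\varepsilon$ of $C$, which is diagonal with entries $\pm1$. So $B=\varepsilon+N$, where all entries of $N$ are divisible by $\sigma-1$.

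Since $(\sigma-1)^p$ is divisible by $p$, the principal submatrix $B_S$ has the $p$-adically convergent inverse
$$B_S^{-1}=\sum_{k\ge0}(-\varepsilon_SN_S)^k\,\varepsilon_S .$$
An entry of the $k$-th term is a sum over sequences $i_0,\dots,i_k$ of components of $S$. The contribution of a sequence does not otherwise depend on $S$, and it is divisible by $p^{\lfloor k/p\rfloor}$. The sequence visits at most $k+1$ components, and $\lfloor k/p\rfloor\ge(k+1)/p-1$.

Extend $B_S^{-1}$ by zero outside $\widetilde S$. We conclude that each of its numerical entries is a $1$-small function of $S$.

*The surgery formula.* We use the Århus formula [BGRT]. Choose a string link whose closure is $\widetilde O\cup\widetilde C$. After applying $\chi^{-1}$, its Kontsevich integral, normalized for surgery, is the exponential of its struts times a series $P$ without struts. No strut has an end on $\widetilde O$. Deleting a strand amounts to discarding the diagrams that have a leg on it.

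The invariant $Z$ of the pair obtained by surgery on $\widetilde S$ is computed by joining all $\widetilde C$-labelled legs of $P$ in pairs, with weights $-B_S^{-1}$. The remaining normalizations are a fixed factor coming from the unknot, and legless factors, which we discard.

Fix a degree bound. Only diagrams of $P$ with a bounded number of nodes contribute within that bound. As they have no struts, these diagrams have bounded degree and a bounded number of legs.

Their coefficients have denominators bounded independently of the string link. This holds for the Kontsevich integral in bounded degree [Le]. It remains true after applying $\chi^{-1}$, because a diagram of bounded degree touches a bounded number of strands.

So each coefficient of $Z$ within the degree bound is a polynomial in the entries of $B_S^{-1}$, of bounded degree and with bounded denominators. It is therefore $c'$-small, with $c'$ independent of $C$. Finally, $\lambda$ is a fixed rational polynomial in finitely many such coefficients. ∎

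**Proposition 4.** *If two pairs are $Y_{n+1}$-equivalent, their values of $\lambda$ differ by a number of valuation at least $n/(3p)-c$, for $n\ge1$.*

*Proof.* It suffices to treat a single surgery on a connected clasper with $n+1$ nodes. By inserting Hopf pairs, we may assume that the clasper is a tree.

The $n$ edges between its nodes can be properly coloured with three colours. So some $r\ge n/3$ of them are pairwise disjoint. Cut all other edges between nodes. This gives two-node claspers $H_1,\dots,H_r$ and some one-node claspers.

Perform the one-node surgeries first. By (F), the change in $\lambda$ is the alternating sum of $\lambda$ over the subsets of $\{H_1,\dots,H_r\}$. By (Q4), replace each $H_j$ by a $\pm1$-framed boundary link $I_j$ in its regular neighbourhood. The union of these links is admissible.

The underlying pair is itself obtained from $(S^3,O)$ by surgery on an admissible link $I_0$. After sliding the other components over $I_0$, we may assume that $I_0\cup\dots\cup I_r$ is admissible in $(S^3,O)$.

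By (1), the change in $\lambda$ is a sum of terms $\lambda[R]$ with $|R|\ge r$. Lemma 3 completes the proof. ∎

## 5. Proof of Theorem A

### Values of $\lambda$

Call a null Y-link for $(S^3,O)$ *Brunnian* if surgery on every proper sublink returns $(S^3,O)$.

**Lemma 5.** *Let $(M,K)$ be obtained by surgery on a Brunnian null Y-link $G$ with $r$ components.*

(a) *If $r>8$, then $z(M,K)$ has only terms with at least six loops, and $\lambda(M,K)=0$.*

(b) *If $r=8$ and $\langle G\rangle$ is connected, then $z(M,K)=\operatorname{Hair}\langle G\rangle$, up to legless terms and terms with at least six loops. Moreover*
$$\lambda(M,K)=p\cdot w\big(\operatorname{Hair}L\langle G\rangle\big).$$

*Proof.* Both $z$ and $\lambda$ vanish on the unknot. Hence $z(M,K)=z[G]$ and $\lambda(M,K)=\lambda[G]$. The statements about $z$ now follow from (Q2).

Each component of $G$ lifts to $p$ null components in the branched cover $(S^3,\widetilde O)$. By (1), $\lambda[G]$ is the sum of $w(z[R])$ over the sets $R$ of lifts that contain at least one lift of every component. By (Q2), the terms with $|R|>8$ vanish. This proves (a).

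In case (b), the remaining sets $R$ choose exactly one lift of each component. They are indexed by $j\in\{0,\dots,p-1\}^8$.

Consider a monomial term of $\langle G\rangle$, given by a graph $\Gamma$ and an integral 1-cochain $v$. Changing the lifts by $j$ replaces $v$ by $v+\delta j$. Equivariant linking numbers in the $p$-fold cover are obtained by keeping only the exponents divisible by $p$ and dividing them by $p$.

So this term contributes to $\langle R\rangle$ exactly when $v+\delta j\equiv0\pmod p$, and it then contributes $(\Gamma,[v]/p)$. Since $\Gamma$ is connected, there are $p$ such choices of $j$ if $[v]\in pH^1(\Gamma;\mathbb Z)$, and none otherwise. Thus $\sum_R\langle R\rangle=p\,L\langle G\rangle$, and (Q2) gives the formula. ∎

Let $\mathbf K$ be the Grothendieck group of oriented knots in $S^3$ under connected sum. Both $z$ and $\lambda$ extend to homomorphisms on $\mathbf K$. Let
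$$V=\{\kappa\in\mathbf K:\ z(\kappa)\text{ has only terms with at least six loops}\}.$$

**Lemma 6.** *Let $D$ be a connected diagram with at least one leg and $h\ge6$ loops that is nonzero over $\mathbb Q$. Then $K_D\in V$ and $\lambda(K_D)=0$.*

*Proof.* By AS, no two legs of $D$ meet at a node. So $D$ is a trivalent graph with $2h-2$ vertices, with legs attached along its edges.

Cut the clasper into a Y-link $G'\cup G''$. Here $G'$ corresponds to the $2h-2$ vertices, and $G''$ to the nodes carrying legs. By (F), surgery on $G''$ returns $(S^3,O)$. So does surgery on $G''$ together with any proper sublink of $G'$.

The leaves of $G'$ are small circles, and Y-surgery preserves linking numbers. So after surgery on $G''$, the link $G'$ is a Brunnian null Y-link with $2h-2>8$ components. Apply Lemma 5(a). ∎

**Lemma 7.** *There is $\kappa_1\in V$ with $\lambda(\kappa_1)\ne0$.*

*Proof.* Let $D$ be one of the four necklaces in $X$. One edge $e$ is labelled $t-1$, and the others are labelled by powers of $t$. The graph stays connected when $e$ is removed.

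We build a null Y-link $G$ for $(S^3,O)$, with zero-framed leaves and one component for each vertex of $D$.

* For each edge other than $e$, use a small Hopf pair of leaves.
* For $e$, use two leaves that form the Borromean rings with $O$. Their equivariant linking number is $\pm t^k(t-1)$. They bound disjoint discs in $S^3$, and we keep the rest of $G$ off these discs.

Winding an edge of $G$ around $O$ multiplies the corresponding label by $t^{\pm1}$. So we can arrange that $\langle G\rangle=\pm D$.

By (F), $G$ is Brunnian. If we forget $O$, the two special leaves are free, so all components can be deleted in turn. The surgery therefore produces a knot in $S^3$.

Let $\kappa_1$ be the signed sum of these four knots for which the contractions add up to $X$. Lemma 5(b) and Proposition 2 give $\kappa_1\in V$ and
$$\lambda(\kappa_1)=-p\cdot w(\operatorname{Hair}Q)\ne0.\qquad∎$$

### The two filtrations

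In each case of Theorem A, we define subgroups $\mathbf K=\mathbf K_1\supset\mathbf K_2\supset\cdots$ with four properties.

1. $\mathbf K_n/\mathbf K_{n+1}$ embeds in $E_n$.
2. Every element of $\mathbf K_n$ has the form $K-K'$, where $(S^3,K)$ and $(S^3,K')$ are $Y_n$-equivalent.
3. If $D$ has $n$ nodes, then $K_D\in\mathbf K_n$.
4. If $\kappa\in\mathbf K_n$ and $z(\kappa)$ has no terms with at most $n$ nodes, then $\kappa$ has finite order modulo $\mathbf K_{n+1}$.

*Gropes.* Let $\mathbf K_n$ be the kernel of the map from $\mathbf K$ to knots modulo grope cobordism of class $n+1$. Properties 1–3 follow from the description of this relation by simple claspers. Property 4 is (Q5).

*Homology cylinders.* Fix an oriented nonseparating curve $\alpha\subset\Sigma\times\{\frac12\}$, framed by the surface. Let $\iota(K)$ be obtained from $\Sigma\times[0,1]$ by replacing a neighbourhood of $\alpha$ with the exterior of $K$. The meridian of $K$ is glued to the parallel of $\alpha$, and the longitude of $K$ to the meridian of $\alpha$.

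Then $\iota(K)$ is a homology cylinder, and $\iota(K\#K')=\iota(K)\iota(K')$. Let $\mathbf K_n$ be the kernel of the induced homomorphism $\mathbf K\to\mathcal{IC}_g/Y_n$. Properties 1 and 3 are immediate.

For property 2, embed $\Sigma\times[0,1]$ in the exterior of $O$ so that $\alpha$ is a zero-framed meridian. Replacing it by $\iota(K)$ produces $(S^3,K)$. So a $Y_n$-equivalence between $\iota(K)$ and $\iota(K')$ gives one between the two pairs.

For property 4, use the tangle presentation of [CHM]. There $\iota(K)$ is the trivial cylinder with $K$ tied into one strand, which multiplies the invariant of that strand by $Z(K)$. If $z(K)$ and $z(K')$ agree through $n$ nodes, then so do the LMO invariants of $\iota(K)$ and $\iota(K')$. Now apply (Q6).

### The induction

Starting from the element $\kappa_1$ of Lemma 7, we construct elements $\kappa_n\in V\cap\mathbf K_n$.

Suppose that $\kappa_n$ is given. By property 2 and (Q3), $z(\kappa_n)$ has no terms with fewer than $n$ nodes, and its $n$-node part is an integer combination of diagrams.

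The AS and IHX relations preserve the number of loops. Since $\kappa_n\in V$, we may discard from this combination all diagrams with at most five loops. We may also discard any diagram that vanishes over $\mathbb Q$. What remains has the form
$$\sum_i b_iD_i,\qquad b_i\in\mathbb Z,$$
where each $D_i$ has $n$ nodes and satisfies the hypotheses of Lemma 6.

By (Q3), we can choose signs so that the element
$$\kappa_n'=\kappa_n-\sum_i\pm\, b_iK_{D_i}$$
has no terms with at most $n$ nodes in $z(\kappa'_n)$. By property 3 and Lemma 6,
$$\kappa_n'\in V\cap\mathbf K_n\qquad\text{and}\qquad\lambda(\kappa_n')=\lambda(\kappa_n).$$
By property 4, $\kappa_n'$ has some finite order $N_n$ modulo $\mathbf K_{n+1}$. Put $\kappa_{n+1}=N_n\kappa'_n$, which lies in $V\cap\mathbf K_{n+1}$.

This construction gives
$$\lambda(\kappa_{n+1})=N_1\cdots N_n\,\lambda(\kappa_1).$$
On the other hand, property 2 and Proposition 4 give $v_p(\lambda(\kappa_{n+1}))\ge n/(3p)-c$. Since $\lambda(\kappa_1)\ne0$, we obtain
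$$\sum_{j=1}^n v_p(N_j)\ \ge\ \frac n{3p}-c-v_p(\lambda(\kappa_1)).$$
By property 1, $N_j$ is the order of an element of $E_j$, so $v_p(N_j)\le e_j$. This proves **Theorem A**. ∎

**Remark.** The induction uses that the integral lattice of leading terms splits according to the number of loops. For the Vassiliev filtration, the STU relation mixes loop numbers, so this argument does not apply there.

## 6. Proof of Theorem C

Kuperberg observed that, modulo the other three-loop graphs, IHX moves on the tetrahedron act on odd coefficients through $SL(3,\mathbb Z)$ [Ku, §5]. Odd polynomials have no coinvariants for this group. Odd rational functions do, and residues detect them.

### Orienting the tetrahedron

Let $\Gamma$ be a vertex-oriented tetrahedron. Choose a vertex as the *hub*, and orient the opposite triangle, the *rim*. Orient the three spokes away from the hub, and call them $x,y,y'$ in the cyclic order at the hub.

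Let $k$ be a rim edge. Let $r$ be the number of rim vertices whose cyclic order is not (incoming rim edge, outgoing rim edge, spoke). Regard oriented edges as cohomology classes, and put
$$o_\Gamma=(-1)^r\,k\wedge x\wedge y\in\Lambda^3H^1(\Gamma;\mathbb Z).$$

This is a generator, and it is independent of the choices.

* We have $x+y+y'=0$, and rim edges differ by spokes. So the choice of $k$ and the cyclic naming of the spokes do not matter.
* Reversing the rim replaces $k$ by $-k$ and $r$ by $3-r$.
* Reversing the cyclic order at any one vertex negates $o_\Gamma$. So independence of the hub need only be checked for the vertex orientation induced by the boundary of a solid tetrahedron. The rotation group $A_4$ preserves this orientation and permutes the hubs transitively. It acts on $H^1$ with determinant 1, because it has no subgroup of index two.

### The residue functional

Put $a=(a_1,a_2,a_3)=(2,\frac32,\frac54)$. These three numbers are multiplicatively independent. Put $u_i=a_ie^{s_i}$.

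Let $\operatorname{Res}$ denote the coefficient of $(s_1s_2s_3)^{-1}$ in $\mathbb Q((s_1))((s_2))((s_3))$. It vanishes on partial derivatives.

For a tetrahedron $\Gamma$ with labels $f_e\in\mathbb Q(t)$, define
$$\rho(\Gamma,f)=\sum_{\gamma:\,H^1(\Gamma;\mathbb Z)\,\xrightarrow{\sim}\,\mathbb Z^3}\det(\gamma)\ \operatorname{Res}\prod_ef_e\big(u^{\gamma(e)}\big),$$
where the determinant is taken with respect to $o_\Gamma$. Set $\rho=0$ on all other graphs.

Let a bar denote the substitution $t\mapsto t^{-1}$ in all labels.

**Lemma 8.** *The sum has finitely many nonzero terms, $\rho$ respects the relations on beaded diagrams, and $\rho(\bar D)=-\rho(D)$.*

*Proof.* Call an edge $e$ *polar* for $\gamma$ if $a^{\gamma(e)}$ is a pole of $f_e$. The product in the definition of $\rho$ is a power series divided by powers of the linear forms $\gamma(e)\cdot s$, for the polar edges $e$.

Suppose that these forms do not span a three-dimensional space. Then some nonzero constant vector field $\partial$ kills them all. The numerator has a $\partial$-antiderivative, so the whole product does too, and its residue is zero.

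Hence a contributing $\gamma$ has three linearly independent polar edges. By multiplicative independence, only finitely many values of $\gamma(e)$ make a given edge polar. So only finitely many $\gamma$ contribute.

Linearity, edge reversal and AS are clear. Holonomy holds because the three outgoing edges at a vertex sum to zero in $H^1$.

Now consider an IHX relation that involves a tetrahedron. Choose the hub so that the central edge lies on the rim. The relation says that the difference of two tetrahedra, related by exchanging two spokes along the rim, is a graph with a digon.

The two tetrahedra have the same cyclic order at the hub, and we may take $r=0$ for both. Choose $k$ different from the central edge. Under the canonical identification of their cohomology groups, both then have $o_\Gamma=k\wedge x\wedge y$, and their labelled edges have the same classes. So $\rho$ takes the same value on both, and it vanishes on the third graph.

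Finally, the bar has the effect of replacing $\gamma$ by $-\gamma$, and $\det(-\gamma)=-\det\gamma$. ∎

Put $(n_1,n_2,n_3)=(2,6,20)$, so that $a_i+a_i^{-1}=2+1/n_i$. Let
$$g_i(t)=\frac{(1-t)^2}{t-n_i(1-t)^2}.$$
Then $g_i(t^{-1})=g_i(t)$, and the only poles of $g_i$ are simple poles at $a_i^{\pm1}$.

Let $D$ be the tetrahedron whose rim edges $k_1,k_2,k_3$ are labelled $tg_1,tg_2,tg_3$, and whose spokes are labelled 1. The rim edges form a basis of $H^1$. A contributing $\gamma$ must send each $k_i$ to plus or minus the $i$-th standard basis vector. Summing over these eight choices gives
$$\rho(D)=\pm\prod_{i=1}^3(a_i-a_i^{-1})\operatorname*{Res}_{s=0}g_i(a_ie^s)=\pm\frac1{(n_1n_2n_3)^2}\ne0.\tag{2}$$

### The knot

Let $J_i$ be the twist knot with Seifert matrix
$$A_i=\begin{pmatrix}-1&1\\0&n_i\end{pmatrix}.$$
Let $J=J_1\#J_2\#J_3$, with the summands tied in disjoint balls. Twist knots are invertible, so $J$ is invertible.

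In the $i$-th ball, let $l_i$ and $l_i'$ be two parallel, zero-framed meridians of the second band of the Seifert surface. By the usual Seifert matrix formula, their equivariant linking number is, up to a factor $\pm t^k$,
$$(1-t)\big((A_i-tA_i^T)^{-1}\big)_{22}=-g_i(t).$$
Leaves in different balls have equivariant linking number zero.

Form a null Y-link $G=Y_0\cup Y_1\cup Y_2\cup Y_3$ as follows.

* The three leaves of $Y_0$ form small Hopf pairs with one leaf of each of $Y_1,Y_2,Y_3$.
* The other two leaves of $Y_i$ are $l_i$ and $l'_{i-1}$, with indices modulo 3.
* All edges avoid the six small discs bounded by the $l_i$ and $l_i'$.

Only one pairing of the leaves contributes to $\langle G\rangle$, and it gives a tetrahedron. By winding edges of $G$ around $J$, we arrange that $\langle G\rangle=\pm D$.

If we forget $J$, the leaves $l_i$ are free, so surgery on $G$ returns $S^3$. Let $K\subset S^3$ be the resulting knot. Its reverse $-K$ is obtained by the same surgery from $-J$. Reversing $J$ replaces $t$ by $t^{-1}$ in all equivariant linking numbers.

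By (F) and (Q1), modulo diagrams with more than four vertices,
$$Z^{\rm rat}(K)-Z^{\rm rat}(J)=\pm D,\qquad Z^{\rm rat}(-K)-Z^{\rm rat}(-J)=\pm\bar D,$$
with the same sign in both formulas. Since $J=-J$, we obtain, to the same order,
$$Z^{\rm rat}(K)-Z^{\rm rat}(-K)=\pm(D-\bar D).$$
By Lemma 8 and (2), $\rho(D-\bar D)=2\rho(D)\ne0$. So $Z^{\rm rat}$ distinguishes $K$ from $-K$ at three loops. Both knots are S-equivalent to $J$, by (Q1).

Finally, $\operatorname{Hair}(D-\bar D)$ consists of three-loop diagrams with an odd number of legs, and these vanish [MO, Ku]. So $D-\bar D$ is a nonzero element of the kernel of the hair map. This proves **Theorem C**. ∎

## References

* **[BGRT]** D. Bar-Natan, S. Garoufalidis, L. Rozansky, D. Thurston, *The Århus integral of rational homology 3-spheres I, II*, Selecta Math. 8 (2002).
* **[CHM]** D. Cheptea, K. Habiro, G. Massuyeau, *A functorial LMO invariant for Lagrangian cobordisms*, Geom. Topol. 12 (2008).
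* **[CST]** J. Conant, R. Schneiderman, P. Teichner, *Higher order intersections in low-dimensional topology*, arXiv:1011.6026.
* **[CT]** J. Conant, P. Teichner, *Grope cobordism and Feynman diagrams*, Math. Ann. 328 (2004).
* **[GGP]** S. Garoufalidis, M. Goussarov, M. Polyak, *Calculus of clovers and finite type invariants of 3-manifolds*, Geom. Topol. 5 (2001).
* **[GK1]** S. Garoufalidis, A. Kricker, *A rational noncommutative invariant of boundary links*, Geom. Topol. 8 (2004).
* **[GK2]** S. Garoufalidis, A. Kricker, *Finite type invariants of cyclic branched covers*, Topology 43 (2004).
* **[GR]** S. Garoufalidis, L. Rozansky, *The loop expansion of the Kontsevich integral, the null-move and S-equivalence*, Topology 43 (2004).
* **[Ha]** K. Habiro, *Claspers and finite type invariants of links*, Geom. Topol. 4 (2000).
* **[HM]** K. Habiro, G. Massuyeau, *From mapping class groups to monoids of homology cobordisms: a survey*, arXiv:1003.2512.
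* **[Jo]** D. Johnson, *The structure of the Torelli group II*, Topology 24 (1985).
* **[Ku]** G. Kuperberg, *Odd Vassiliev invariants vanish at four loops*, arXiv:2608.11334.
* **[Le]** T. Le, *On denominators of the Kontsevich integral and the universal perturbative invariant of 3-manifolds*, Invent. Math. 135 (1999).
* **[Mar]** J. Marché, *Surgery on a single clasper and the 2-loop part of the Kontsevich integral*, arXiv:math/0410272.
* **[Mas]** G. Massuyeau, *Splitting formulas for the LMO invariant of rational homology three-spheres*, Algebr. Geom. Topol. 14 (2014).
* **[MM]** G. Massuyeau, J.-B. Meilhan, *Characterization of $Y_2$-equivalence for homology cylinders*, J. Knot Theory Ramifications 12 (2003).
* **[MO]** D. Moskovich, T. Ohtsuki, *Vanishing of 3-loop Jacobi diagrams of odd degree*, J. Combin. Theory Ser. A 114 (2007).
* **[Mo]** D. Moussard, *Splitting formulas for the rational lift of the Kontsevich integral*, arXiv:1705.01315.
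* **[NSS1]** Y. Nozaki, M. Sato, M. Suzuki, *Abelian quotients of the Y-filtration on the homology cylinders via the LMO functor*, Geom. Topol. 26 (2022).
* **[NSS2]** Y. Nozaki, M. Sato, M. Suzuki, *Torsion elements in the associated graded of the Y-filtration of the monoid of homology cylinders*, arXiv:2410.10061.
* **[Oh]** T. Ohtsuki (ed.), *Problems on invariants of knots and 3-manifolds*, arXiv:math/0406190.
* **[PM]** B. Patureau-Mirand, *Non injectivity of the "hair" map*, Algebr. Geom. Topol. 12 (2012).
* **[Sp]** *On the Sp-structure of the torsion of the Lie algebra of homology cylinders*, arXiv:2609.26409.
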